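\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Non-uniqueness of the optimizers in the fractional Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46E35, 35R11, 35A02, 35J20}
\keywords{Fractional $p$-Laplacian, Aubin--Talenti functions, Hardy--Sobolev inequality, ground states}

\begin{abstract}
We show that the optimizers of the Sobolev inequality for the Gagliardo seminorm $[\,\cdot\,]_{s,p}$ need not be unique up to translations, dilations and constant multiples. Uniqueness fails in every sufficiently high dimension $N$, for every $s\le N^{-2}$ and suitable exponents $p$. It also fails for the Hardy--Sobolev inequality, and for ground states of the fractional $p$-Laplacian in a ball and in $\R^N$.
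\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0<s<1$, $p>1$ and $0\le\alpha<ps<N$, and set
\[
[u]_{s,p}^p=\int_{\R^{2N}}\frac{|u(z)-u(z')|^p}{|z-z'|^{N+ps}}\,dz\,dz',\qquad p^*_\alpha=\frac{(N-\alpha)p}{N-ps},\qquad p^*=p^*_0 .
\]
This paper concerns the minimization problem
\begin{equation}\label{S}
S_\alpha(p)=\inf_{u\in D^{s,p}(\R^N)\setminus\{0\}}R_\alpha(p,u),\qquad
R_\alpha(p,u)=[u]_{s,p}^p\,\Big(\int_{\R^N}\frac{|u|^{p^*_\alpha}}{|z|^\alpha}\,dz\Big)^{-p/p^*_\alpha},
\end{equation}
where $D^{s,p}(\R^N)=\{u\in L^{p^*}(\R^N):[u]_{s,p}<\infty\}$. The number $S_\alpha(p)$ is the best constant in the fractional Sobolev inequality if $\alpha=0$, and in the fractional Hardy--Sobolev inequality if $\alpha>0$. The optimizers, also called \emph{Aubin--Talenti functions}, describe the loss of compactness in critical problems for the fractional $p$-Laplacian $(-\Delta_p)^s$, the differential of $\frac1p[\,\cdot\,]_{s,p}^p$. They exist, have constant sign and are radially monotone \cite{BMS,MM}.

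Call $u$ and $v$ \emph{equivalent} if $v(z)=c\,u((z-z_0)/r)$ for some $c\ne0$, $r>0$ and $z_0\in\R^N$. Brasco, Mosconi and Squassina \cite{BMS} conjectured that all optimizers for $S_0(p)$ are equivalent to $(1+|z|^{p/(p-1)})^{(ps-N)/p}$. Marano and Mosconi \cite{MM} stated the analogous conjecture for $\alpha>0$. The absence of a classification is a main obstacle in \cite{MPSY,CMS}, where it is bypassed by decay estimates. Behind any conjectured formula lies a more basic question: \emph{are all optimizers equivalent to one another?} We prove that the answer is no.

\bigskip
{\em -- Overview of the method}

We describe the ideas informally, for $\alpha=0$. Instead of a radially non-increasing function $u$ with unit $L^{p^*}$ norm we study its \emph{profile}
\[
g(x)=p^*e^{-p^*x}\,|\{u>e^{-x}\}|,\qquad x\in\R,
\]
which is a probability density. When $s$ is small, the main part of the energy is the cross entropy $-\iint g(x)G(y-x)\log g(y)\,dx\,dy$. For large $p$ the kernel $G$ is a bump of unit width centred at $L=\log p$. An optimal profile therefore concentrates near an arithmetic progression of step $L$. In other words, $u$ resembles a staircase whose consecutive heights have ratio about $p$.

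\bigskip
{\em -- The top of the staircase}

After a dilation, the highest step carrying a substantial mass sits at $x=0$. Above it there may be further steps, at $x=-L,-2L,\dots$, with very small masses. They are governed by a lower order term of the energy, whose strength is $1/K$ with $K\approx p^{2p/N}$. The step at $-jL$ has mass roughly $\exp(-K^{j+1})$, and it is present roughly when $K^{j+1}\lesssim N$. So the step at $-(n-1)L$ disappears as $p$ increases past $N/(2n)$.

\bigskip
{\em -- A discontinuous transition}

The step cannot disappear continuously. It cannot shrink to a point, because a very small ball costs too much energy for its volume. It cannot sink to the level of the next step either, because there is a range of intermediate heights which $\max u$ never takes. Hence the optimizers fall into two classes at positive distance from each other. At some exponent both classes are occupied.

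\bigskip
{\em -- Main results}

\begin{theorem}[Sobolev optimizers]\label{main}
Let $n\ge2$ be an integer and $\eps>0$. There is $N_0=N_0(n,\eps)$ with the following property. For every $N\ge N_0$ and every $s\in\,]0,N^{-2}]$ there exists $p\in\,]2,N[$ with
\begin{equation}\label{near}
\Big|\frac{2np}{N}-1\Big|<\eps
\end{equation}
such that $S_0(p)$ has two optimizers which are not equivalent.
\end{theorem}

\begin{theorem}[Hardy--Sobolev optimizers]\label{mainH}
Let $n,\eps,N,s$ be as in Theorem \ref{main}. For every sufficiently small $\alpha>0$ there exists $p$ satisfying \eqref{near} such that $S_\alpha(p)$ has two optimizers which are not equivalent.
\end{theorem}

Let $B$ be the unit ball. By a \emph{ground state} we mean a nontrivial weak solution of least energy.

\begin{theorem}[Ground states]\label{mainG}
Let $n,\eps,N,s$ be as in Theorem \ref{main}, and consider any one of the problems
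\begin{align}
(-\Delta_p)^su&=\rho|u|^{p-2}u+|u|^{p^*-2}u&&\text{in }B,&&u\in W_0^{s,p}(B),\label{P1}\\
(-\Delta_p)^su&=|u|^{p^*-\rho-2}u&&\text{in }B,&&u\in W_0^{s,p}(B),\label{P2}\\
(-\Delta_p)^su+|u|^{p-2}u&=|u|^{p^*-\rho-2}u&&\text{in }\R^N,&&u\in W^{s,p}(\R^N).\label{P3}
\end{align}
For every sufficiently small $\rho>0$ there exists $p$ satisfying \eqref{near} such that the problem has two nonnegative, radially non-increasing ground states which are not equivalent.
\end{theorem}

{\em -- Discussion}
\begin{itemize}
\item Theorems \ref{main} and \ref{mainH} disprove the conjectures of \cite{BMS,MM}. They also show that these conjectures cannot be repaired by replacing the proposed formula with another function, explicit or not.
\item The two functions in each theorem are global minimizers, and both are radial. The non-uniqueness does not come from symmetry breaking.
\item Since $n$ is arbitrary, uniqueness fails near each of $p=N/4,\,N/6,\,N/8,\dots$, and the number of exceptional exponents tends to infinity with $N$.
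\item The proof needs $N$ large, $p$ comparable to $N$ and $s$ small. We make no claim outside this regime, and we do not estimate $N_0$.
\end{itemize}

{\em -- Comparison with some previous results}

In the classical cases the optimizers are unique up to equivalence. For $s=1$ this goes back to Aubin and Talenti \cite{Au,Ta}; see \cite{GY} for $\alpha>0$. For $p=2$ it is due to Lieb \cite{Lieb} when $\alpha=0$, and to Musina and Nazarov \cite{MN} when $\alpha>0$. For $p=1$ and $\alpha=0$ it is due to Frank and Seiringer \cite{FS}. Recently Lu \cite{Lu} proved uniqueness for the Hardy--Littlewood--Sobolev inequality of order at least two, without assuming conformal exponents. We know of no earlier example of two inequivalent optimizers in \eqref{S}.

Ground states of \eqref{P1} and \eqref{P2} are constructed in \cite{MPSY,CMS}. For $s=1$, positive radial solutions of \eqref{P1}--\eqref{P3} are unique \cite{AY,ST}. For $p=2$ the ground state of \eqref{P3} is unique up to translation and sign, by the theorems of Frank, Lenzmann and Silvestre \cite{FL,FLS}; for uniqueness results in balls see \cite{DIS,FW}. By Theorem \ref{mainG}, these results have no common extension to all $s$ and $p$.

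We borrow two tools. Writing the seminorm through pairs of level sets is an idea from the rearrangement arguments in \cite{AL,FS}. Section \ref{scomp} adapts the classical compactness methods of \cite{BL,Lieb,Lions}.

\medskip
{\em -- Structure of the paper}

\noindent$\bullet$ Section 2 rewrites the energy in terms of the profile, estimates the resulting kernels, and proves compactness for varying $p$.

\noindent$\bullet$ Section 3 analyses the profile of an optimizer. Its outcome is Proposition \ref{gap}.

\noindent$\bullet$ Section 4 deduces the three theorems.

\section{Preliminary results}

\subsection{Notations and parameters}
Fix $n\ge2$ and $0<\delta\le1/(20n)$ with $6\delta<\eps$. Throughout, $N$ is large depending only on $n$ and $\delta$, and $0<s\le N^{-2}$. Positive constants $c,C$ depend only on $n$ and $\delta$, except in Sections \ref{scomp} and \ref{sfinal}, where $N$ and $s$ are fixed. We write $f_\pm=\max\{\pm f,0\}$.

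For $p\in[N/(4n),N/3]$ put
\[
q=p^*,\qquad\sigma=sp,\qquad\theta=\sigma/N,\qquad L=\log p,\qquad K=e^{2qL/N}.
\]
Then $p=(1-\theta)q$, $\theta\le N^{-2}$ and $q\le N/2$. The quantity $K$ is continuous and increasing in $p$, and $K^n=N^{2np/N+o(1)}$. So we can define $p_-<p_+$ by
\[
K^n=\frac{N}{\sqrt{\log\log N}}\quad\text{at }p=p_-,\qquad\qquad K^n=N^{1+5\delta}\quad\text{at }p=p_+ .
\]
From now on $p\in I:=[p_-,p_+]$. Then \eqref{near} holds, and
\begin{equation}\label{Krange}
N^{1/(2n)}\le K\le K^{n-1}\le N^{1-10\delta}.
\end{equation}

Let $\C_p$ be the set of nonzero, nonnegative, radially non-increasing functions in $L^q(\R^N)$. For $u\in\C_p$ let
\[
V(x)=|\{u>e^{-x}\}|,\qquad g(x)=qe^{-qx}V(x),\qquad U(x)=-\log g(x)\in\,]-\infty,+\infty].
\]
We call $g$ the \emph{profile} of $u$. It satisfies $\int g=\|u\|_q^q$. The profiles are exactly the nonzero integrable functions $g\ge0$ for which $e^{qx}g(x)$ is non-decreasing and left-continuous. In particular
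\begin{equation}\label{slope}
g(y)\ge e^{-q(y-x)}g(x)\quad\text{for }x<y,\qquad\text{and hence}\qquad g\le q\int g .
\end{equation}

Dilations of $u$ that preserve $\|u\|_q$ act on $g$ as translations. So every $u\in\C_p$ is equivalent to exactly one element of $\C_p$ whose profile is \emph{normalized}, meaning that
\begin{equation}\label{norm}
\int_\R g=1,\qquad\int_{-\infty}^0g=\frac1N .
\end{equation}
Using this normalized profile we define
\[
\varphi(p,u)=\int_{-\infty}^{b}g,\qquad b=-\Big(n-1-\frac32\delta\Big)L .
\]
Equivalent elements of $\C_p$ have the same value of $\varphi$. This is the invariant that will distinguish our two optimizers.

\subsection{The energy functional}
With $(a)_j=a(a+1)\cdots(a+j-1)$, define
\[
\K(t)=\sum_{j\ge0}k_jt^{2j},\qquad k_j=\frac{(\frac{N+\sigma}2)_j(\frac\sigma2)_j}{(\frac N2+1)_j\,j!},\qquad\Lambda(t)=\frac{\log\K(t)}{\sigma}\qquad(0\le t\le1),
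\]
and $\ell(t)=t\Lambda'(t)$ for $t<1$. Let $G$ be the probability density
\[
G(h)=c_G\,(1-e^{-h})^{p-2}e^{-(1+q\theta)h}\,\K(e^{-qh/N})\,\one_{h>0},
\]
and for $h>0$ and $w\le qh$ set
\[
Q(h,w)=N\big[\Lambda(e^{(w-qh)/N})-\Lambda(e^{-qh/N})\big].
\]
Given a profile $g$ and points $x<y$ with $g(x)>0$, we always write
\[
h=y-x,\qquad w=U(y)-U(x),\qquad t=\Big(\frac{V(x)}{V(y)}\Big)^{1/N}=e^{(w-qh)/N},\qquad\Phi=U(y)+Q(h,w).
\]
The energy density is
\[
W(x,y)=g(x)G(h)\,e^{\theta\Phi}=g(x)g(y)^{-\theta}G(h)\frac{\K(t)}{\K(e^{-qh/N})},
\]
with $W=0$ at all other pairs. We put $E(g)=\iint W$. This functional is homogeneous of degree $1-\theta$.

\begin{lemma}[Reduction to one variable]\label{red}
For $u\in\C_p$ we have $[u]_{s,p}^p=\kappa E(g)$, where $\kappa=\kappa(N,s,p)>0$ is continuous in $p$.
\end{lemma}

\begin{proof}
Use the identity $(a_1-a_0)_+^p=p(p-1)\iint_{a_0\le r_0<r_1<a_1}(r_1-r_0)^{p-2}\,dr_0\,dr_1$ with $r_1=e^{-x}$ and $r_0=e^{-y}$. Tonelli's theorem gives
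\[
[u]_{s,p}^p=2p(p-1)\iint_{x<y}e^{-px}(1-e^{-h})^{p-2}e^{-h}\int_{\{u>e^{-x}\}}\int_{\{u\le e^{-y}\}}\frac{dz'\,dz}{|z-z'|^{N+\sigma}}\,dx\,dy .
\]
The two sets are a ball of some radius $r$ and the complement of a concentric ball of radius $r'$, with $r/r'=t$. For $|z|<\varrho$, the mean of $|z-z'|^{-N-\sigma}$ over the sphere $|z'|=\varrho$ is given by the classical expansion
\[
\varrho^{-N-\sigma}\sum_{j\ge0}\frac{(\frac{N+\sigma}2)_j(1+\frac\sigma2)_j}{(\frac N2)_j\,j!}\Big(\frac{|z|}{\varrho}\Big)^{2j}.
\]
Integrating term by term, the inner double integral equals $\frac{|\mathbb S^{N-1}|^2}{N\sigma}r^N(r')^{-\sigma}\K(t)$. Finally, $r^N(r')^{-\sigma}$ is a constant multiple of $g(x)g(y)^{-\theta}e^{px-q\theta h}$.
\end{proof}

We shall use the auxiliary functions
\[
\omega(\tau)=|\tau|+e^{-\tau}\ge1,\qquad\beta(t)=\min\Big\{N,\frac{t^2}{1-t^2}\Big\}.
\]

\begin{lemma}[Kernel estimates]\label{ker}
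\leavevmode
\begin{enumerate}
\item We have $0\le\Lambda\le CL$ and $1\le\K\le2$. The function $\ell$ is non-decreasing, and
\[
\frac{t^2}4\le\ell(t)\le\frac{t^2}{1-t^2},\qquad\ell(t)(1-t^N)\le\beta(t).
\]
\item As $N\to\infty$, $G(L+\tau)\to\gamma(\tau):=\exp(-\tau-e^{-\tau})$, locally uniformly in $\tau$ and uniformly in $s,p$. Moreover,
\[
G(L+\tau)\le C\exp(-\tau-e^{-\tau}/2)\quad(\tau\in\R),\qquad G(L+\tau)\ge ce^{-2\omega(\tau)}\quad(\tau\ge1-L).
\]
In particular $G(L+\tau)\le Ce^{-|\tau|}$ and $\int_0^hG\le C\exp(-pe^{-h}/2)$.
\item $\int G(h)\,(\ell+\Lambda)(e^{-qh/N})\,dh\le C/K$.
\item $Q$ is increasing and convex in $w$, $Q(h,0)=0$, $|Q|\le CNL$, and
\begin{align}
Q(h,w)&\ge\max\big\{\ell(e^{-qh/N})\,w,\ -N\Lambda(e^{-qh/N})\big\},\label{Q1}\\
Q(h,w)&\le Cw_+&&\text{if }h\ge L/2,\label{Q2}\\
Q(h,w)&\le-\frac cK\min\{|w|,N\}&&\text{if }h\in[L,L+1],\ w\le0.\label{Q3}
\end{align}
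\end{enumerate}
\end{lemma}

\begin{proof}
(1) Gauss's summation formula gives
\[
\K(1)=\frac{\Gamma(\frac N2+1)\,\Gamma(1-\sigma)}{\Gamma(\frac N2+1-\frac\sigma2)\,\Gamma(1-\frac\sigma2)}\le e^{C\sigma L}=1+o(1).
\]
As $k_j>0$, the function $\log\K$ is convex in $\log t$, so $\ell$ is non-decreasing. The inequality $(j+1)k_{j+1}\le(j+\sigma/2)k_j$ yields $(1-t^2)\K'\le\sigma t\K$. This is the upper bound for $\ell$, and it implies the last inequality in (1). The lower bound follows from $k_1\ge\sigma/4$ and $\K\le2$.

(2) For $\tau>-L$,
\[
G(L+\tau)=\frac{c_G}p\Big(1-\frac{e^{-\tau}}p\Big)^{p-2}e^{-\tau}e^{-q\theta(L+\tau)}\K(e^{-q(L+\tau)/N}).
\]
Since $q\theta\le1/N$ and $\K\to1$ uniformly, dominated convergence gives $c_G/p\to1$. The claims follow from $1-r\le e^{-r}$, and from $1-r\ge e^{-2r}$ for $r\in[0,1/2]$.

(3) Both $\ell$ and $\Lambda$ are at most $t^2/(1-t^2)$. For $h=L+\tau\ge1$ and $t=e^{-qh/N}$ this is at most $CK^{-1}(1+e^{-\tau})$, and (2) applies. For $h\le1$ it is at most $C/h$, while $G(h)\le Cph(1-1/e)^{p-3}$.

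(4) We have $\partial_wQ=\ell(e^{(w-qh)/N})$. Together with (1), this gives everything except \eqref{Q2}. For $w\ge0$, convexity gives $Q(h,w)\le\frac w{qh}Q(h,qh)\le CLw/h$, which proves \eqref{Q2}.
\end{proof}

\begin{lemma}[Energy bounds]\label{en}
Every profile satisfies $E(g)\ge\frac12(\sup g)^{-\theta}\int g$. If $H$ is defined by $\inf\{E(g):\int g=1\}=1+\theta H$, then $H\le C$.
\end{lemma}

\begin{proof}
The first claim follows from $1\le\K\le2$. For the second, take $g(x)=\sum_{k\ge0}2^{-k-2}e^{-|x-kL|}$. This is a profile with $\int g=1$ and $\int g^{1/2}\le C$. Since $|U'|\le1$ and $g(x+L)\ge g(x)/2$, we have $w\le1+|h-L|$. By Lemma \ref{ker}(4),
\[
e^{\theta\Phi}=g(x)^{-\theta}e^{\theta w}e^{\theta Q}\le g(x)^{-\theta}e^{\theta(1+|h-L|)}\Big(1+C\theta\big(1+|h-L|+NL\one_{h<L/2}\big)\Big).
\]
Lemma \ref{ker}(2) and H\"older's inequality give
\[
E(g)\le(1+C\theta)\int g^{1-\theta}\le(1+C\theta)\Big(\int g^{1/2}\Big)^{2\theta}\le1+C\theta.\qedhere
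\]
\end{proof}

\subsection{Compactness results}\label{scomp}
Here $N$ and $s$ are fixed and $0\le\alpha<sp_-$. The space $C_c^\infty(\R^N)$ is dense in $D^{s,p}(\R^N)$ \cite[Theorem 2.1]{BMS}. Hence $S_\alpha(p)$ is an infimum of continuous functions of $(\alpha,p)$, and so it is upper semicontinuous.

The best constant in Hardy's inequality $\int|u|^p|z|^{-\sigma}\le C[u]_{s,p}^p$ is given by an explicit integral \cite[Theorem 1.1]{FS}, and it is bounded for $p\in I$. By H\"older's inequality,
\begin{equation}\label{HH}
\int\frac{|u|^{p^*_\alpha}}{|z|^\alpha}\,dz\le\big(C[u]_{s,p}^p\big)^{\alpha/\sigma}\,\|u\|_q^{q(1-\alpha/\sigma)}.
\end{equation}
Lemmas \ref{red} and \ref{en} with \eqref{slope} give $\inf_IS_0>0$, and then \eqref{HH} gives $\inf_IS_\alpha>0$.

\begin{lemma}[Splitting]\label{split}
Let $p_k\to p$ in $I$, and put $r_k=(p_k)^*_\alpha$ and $r=p^*_\alpha$. Let $u_k\in\C_{p_k}$ with $[u_k]_{s,p_k}$ bounded. Along a subsequence, $u_k\to u$ a.e., $S_\alpha(p_k)\to\bar S>0$, and for some $d\ge0$
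\[
\int\frac{u_k^{r_k}}{|z|^\alpha}\to\int\frac{u^r}{|z|^\alpha}+d,\qquad\lim_k\,[u_k]_{s,p_k}^{p_k}\ge[u]_{s,p}^p+\bar S\,d^{p/r}.
\]
\end{lemma}

\begin{proof}
Let $q_k=p_k^*$. Monotonicity and Sobolev's inequality give
\begin{equation}\label{radial}
u_k(z)\le C|z|^{-N/q_k}.
\end{equation}
Helly's theorem provides $u$, and $d\ge0$ by Fatou's lemma.

For $0<a<1$ let $v_k=\min\{(u_k-a)_+,1/a\}$ and $v_k'=u_k-v_k$, and define $v$ from $u$ in the same way. Both $v_k$ and $v_k'$ are non-decreasing functions of $u_k$, so
\[
[u_k]_{s,p_k}^{p_k}\ge[v_k]_{s,p_k}^{p_k}+[v'_k]_{s,p_k}^{p_k}.
\]
The $v_k$ are uniformly bounded and supported in a fixed ball, and
\[
0\le\big(u_k^{r_k}-(v_k')^{r_k}\big)|z|^{-\alpha}\le r_ku_k^{r_k-1}v_k|z|^{-\alpha}\le Cv_k|z|^{-N+N/q_k}.
\]
By dominated convergence, $\lim\int(v_k')^{r_k}|z|^{-\alpha}\ge d$. Fatou's lemma now gives $\lim[u_k]_{s,p_k}^{p_k}\ge[v]_{s,p}^p+\bar Sd^{p/r}$. Let $a\to0$.
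\end{proof}

We write $(p_k,u_k)\to(p,u)$ if $p_k\to p$, $u_k\to u\in\C_p$ a.e., and $[u_k]_{s,p_k}\to[u]_{s,p}<\infty$. In this case Lemma \ref{split} with $\alpha=0$ gives $\|u_k\|_{q_k}\to\|u\|_q$. The profiles converge a.e.\ by \eqref{radial}, hence in $L^1$ by Scheff\'e's lemma. The primitive of a profile is strictly increasing wherever it is positive, so the translations needed to achieve \eqref{norm} also converge. Therefore
\begin{equation}\label{cont}
(p_k,u_k)\to(p,u)\quad\Longrightarrow\quad\varphi(p_k,u_k)\to\varphi(p,u).
\end{equation}

\begin{lemma}[Compactness]\label{comp}
Let $p_k\to p$ in $I$ and $u_k\in\C_{p_k}$ with $R_\alpha(p_k,u_k)-S_\alpha(p_k)\to0$. Up to a subsequence, dilations and multiples, $(p_k,u_k)\to(p,u)$, where $u$ is an optimizer for $S_\alpha(p)$. Moreover $S_\alpha$ is continuous on $I$.
\end{lemma}

\begin{proof}
Normalize $\int u_k^{r_k}|z|^{-\alpha}=1$. The seminorms are bounded, so $\|u_k\|_{q_k}\ge c$ by \eqref{HH}. By Lemma \ref{en} the profiles satisfy $\sup g_k\ge c$. After a norm-preserving dilation, $g_k(0)\ge c$, that is, $|\{u_k>1\}|\ge c$.

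In Lemma \ref{split} we thus have $u\ne0$, so $d<1$, and
\[
\bar S\ge[u]_{s,p}^p+\bar Sd^{p/r}\ge S_\alpha(p)(1-d)^{p/r}+\bar Sd^{p/r}.
\]
Since $\bar S\le S_\alpha(p)$ and $p<r$, this forces $d=0$ and $\bar S=[u]_{s,p}^p=S_\alpha(p)$.
\end{proof}

\section{The profile of an optimizer}

In this section $p\in I$, and $g$ is the normalized profile of an arbitrary optimizer $u\in\C_p$ for $S_0(p)$. Thus $g\le q$, $E(g)=1+\theta H$, and
\begin{equation}\label{min}
E(\bar g)\ge(1+\theta H)\Big(\int\bar g\Big)^{1-\theta}\qquad\text{for every profile }\bar g .
\end{equation}
Let $\PP$ be the probability measure $g(x)G(y-x)\,dx\,dy$ on $\R^2$, and set
\[
\Psi(x)=\int G(y-x)\,U_+(y)\,dy\in[0,+\infty],\qquad\mu(y)=\int_y^{y+1}g .
\]
The function $\Psi$ is large at $x$ when $g$ is small near $x+L$. Indeed, Jensen's inequality and Lemma \ref{ker}(2) give
\begin{equation}\label{jen}
\Psi(x)\ge c\,e^{-2\omega(\tau)}\log\frac1{\mu(x+L+\tau)}\qquad\text{for }\tau\ge1-L .
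\end{equation}

\subsection{First and second variation}

\begin{lemma}[Entropy bound]\label{ent}
If $0\le f\le1$ and $m=\int fg>0$, then
\[
\int f(x)\,\Phi\,d\PP\ge\int fg\,\Psi-Cm-\frac{Cm}K\min\Big\{\log\frac1m,N\Big\}.
\]
Consequently
\begin{equation}\label{cross}
|H|\le C,\qquad\int g\,\Psi=\int U_+(y)\,d\PP\le C .
\end{equation}
\end{lemma}

\begin{proof}
Since $U_-\le g$ and $G\le C$, we have $\int G(y-x)U(y)\,dy\ge\Psi(x)-C$. For fixed $h$, Jensen's inequality gives
\[
\int f(x)g(x)\log\frac{g(x)}{g(x+h)}\,dx\ge m\log m .
\]
The first claim follows from \eqref{Q1} and Lemma \ref{ker}(3). For \eqref{cross}, take $f=1$ and note that $\int\Phi\,d\PP\le H\le C$, because $e^{\theta\Phi}\ge1+\theta\Phi$.
\end{proof}

Variations of $g$ must preserve the monotonicity of $V$. To construct them, let
\[
e_\xi(x)=qe^{-q(x-\xi)}\one_{x>\xi},\qquad d\nu(\xi)=e^{-q\xi}\,dV(\xi).
\]
Then $g=\int e_\xi\,d\nu(\xi)$, and $\nu$ is a probability measure. For a Borel function $\chi$ with $|\chi|\le1$, define on $\{g>0\}$
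\[
\tilde\chi(x)=\frac1{V(x)}\int_{]-\infty,x[}\chi\,dV,\qquad\text{so that}\qquad\tilde\chi g=\int e_\xi\,\chi(\xi)\,d\nu(\xi).
\]
For $|\epsilon|\le1/2$ the function $g_\epsilon=(1+\epsilon\tilde\chi)g$ is a profile. Write $a=\tilde\chi(x)$ and $a'=\tilde\chi(y)$. Then
\begin{equation}\label{var}
E(g_\epsilon)=\iint W\,\frac{1+\epsilon a}{(1+\epsilon a')^\theta}\,e^{\theta D_\epsilon},\qquad D_\epsilon=N[\Lambda(t_\epsilon)-\Lambda(t)],\qquad t_\epsilon^N=t^N\frac{1+\epsilon a}{1+\epsilon a'} .
\end{equation}
The definition of $\tilde\chi$ gives $|a-a'|\le2(1-t^N)$ and $1-t_\epsilon^N\ge(1-t^N)/3$. By Lemma \ref{ker}(1),
\begin{equation}\label{D}
\partial_\epsilon D_\epsilon=\frac{\ell(t_\epsilon)(a-a')}{(1+\epsilon a)(1+\epsilon a')},\qquad|\partial_\epsilon D_\epsilon|\le C\beta(t_\epsilon)\le CN .
\end{equation}
When $t=1$ we have $a=a'$ and $D_\epsilon=0$, and we read $\ell(t)(a-a')$ as $0$.

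\begin{lemma}[First variation]\label{first}
Let $J$ be an interval with $m=\nu(J)>0$. Take $\chi=\one_J$ and set
\[
F_J=\iint W\,(1+\ell(t))\,(a'-a)_+ .
\]
Then
\[
\inf_{J+[0,1]}\Psi\le C+\frac CK\min\Big\{\log\frac1m,N\Big\}+C\,\frac{F_J}m .
\]
If $J=\,]-\infty,\xi[$, then $F_J=0$ and $\iint_{x<\xi}W\le2m$.
\end{lemma}

\begin{proof}
By \eqref{D} we may differentiate \eqref{var} at $\epsilon=0$. Using \eqref{min}, we find
\[
\iint W\big[(1-\theta)a+\theta(1+\ell(t))(a-a')\big]=(1-\theta)(1+\theta H)\,m .
\]
Hence
\[
m+\theta\int a\,\Phi\,d\PP\le\iint Wa\le(1+\theta H)m+2\theta F_J .
\]
At least half of the mass of $\tilde\chi g$ lies in $J+[0,1]$. So Lemma \ref{ent} with $f=\tilde\chi$ gives the first claim. If $J=\,]-\infty,\xi[$, then $\tilde\chi$ is non-increasing and equals $1$ for $x<\xi$, which gives the second.
\end{proof}

\begin{lemma}[Second variation]\label{second}
If $\chi$ is $1$-Lipschitz and $|\chi|\le1$, then
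\[
\int\big(\chi(y)^2-2\chi(x)\chi(y)\big)\,d\PP+\Big(\int\chi g\Big)^2\ge-CL^{-1/2}.
\]
\end{lemma}

\begin{proof}
Take $\epsilon=L^{-1/4}$, $m=\int\tilde\chi g$ and $D^*=|D_\epsilon|+|D_{-\epsilon}|\le CN$. In \eqref{var} apply $e^r\le1+r+r^2$, valid for $|r|\le1$, with $r=\theta(D_{\pm\epsilon}-\log(1\pm\epsilon a'))$. Expanding the logarithm gives
\[
\frac{E(g_\epsilon)+E(g_{-\epsilon})}2\le E(g)+\theta\iint W\Big[\frac{\epsilon^2}2(a'^2-2aa')+C(\epsilon^4+D^*+\theta)\Big].
\]
By \eqref{min} and $r^{-\theta}\ge1-\theta\log r$, the left side is at least $E(g)\big(1-\theta(\epsilon^2m^2/2+C\epsilon^4)\big)$. Thus
\begin{equation}\label{sv}
\iint W(a'^2-2aa')+E(g)m^2\ge-C\epsilon^2-C\epsilon^{-2}\Big(\theta+\iint WD^*\Big).
\end{equation}

Next we compare $W$ with $\PP$. By \eqref{Q1}, $\Phi\ge-\log q-N\Lambda(e^{-qh/N})$. Hence
\begin{equation}\label{tv}
\int|e^{\theta\Phi}-1|\,d\PP=\theta H+2\int(1-e^{\theta\Phi})_+\,d\PP\le C\theta\Big(L+\frac NK\Big)\le\frac1{NL}.
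\end{equation}
By Lemma \ref{ker}(2) and \eqref{cross}, the set $\{h<L/2\}\cup\{U(y)>qL/5\}$ has $\PP$-measure at most $C/(NL)$. By \eqref{tv}, the integral of $W$ over it obeys the same bound. Outside this set $w\le qL/4$, so $t^2\le K^{-1/4}$ and $D^*\le CK^{-1/4}$ by \eqref{D}. Therefore $\iint WD^*\le C/L$, and the right side of \eqref{sv} is at least $-CL^{-1/2}$.

By \eqref{tv} we may replace $W\,dx\,dy$ by $d\PP$, and $E(g)$ by $1$. It remains to replace $\tilde\chi$ by $\chi$. For the variable $x$,
\[
\int|\tilde\chi-\chi|\,g\le\iint(x-\xi)\,e_\xi(x)\,dx\,d\nu(\xi)=\frac1q .
\]
For the variable $y$,
\[
|\tilde\chi(y)-\chi(y)|\le\frac1L+2\,\frac{V(y-1/L)}{V(y)}\le\frac1L+2q\,e^{U(y)-q/L},
\]
and $\PP\{U(y)>q/(2L)\}\le CL/q$ by \eqref{cross}. So the replacement costs at most $C/L$.
\end{proof}

\subsection{Localization of the mass}

\begin{lemma}[Localization]\label{loc}
For $k=0,1,2$ we have $\int_{kL-C}^{kL+C}g\ge c$. Moreover,
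\[
\Psi\ge c\log L\qquad\text{on }\ ]-\infty,-\delta L]\cup[\delta L,2\delta L].
\]
\end{lemma}

\begin{proof}
{\sc Step 1.} We claim that for every $x'\in\R$
\begin{equation}\label{step1}
e^{-C\Psi(x')}\le C\int g(x)e^{-|x-x'|}\,dx+CL^{-1/2}.
\end{equation}
Let $\zeta(\tau)=(1-\operatorname{dist}(\tau,[1,2]))_+$ and $y'=x'+L$, and put
\[
\zeta_1=\zeta(\cdot-y'),\qquad\zeta_2=\zeta(\cdot-y'-4),\qquad\zeta_3=\zeta(\cdot-y'-L-8).
\]
By \eqref{jen}, $m_i:=\int\zeta_ig\ge e^{-C\Psi(x')}$ for $i=1,2$. The function $\chi_0=m_1\zeta_2-m_2\zeta_1$ is supported in $[y',y'+7]$ and satisfies $\int\chi_0g=0$.

For $x=y'+r$ with $r\in[0,7]$, the integral $\int G(y-x)\zeta_3(y)\,dy$ converges uniformly, as $N\to\infty$, to $\int\gamma(\tau+8-r)\zeta(\tau)\,d\tau$. This limit is strictly increasing in $r$, because $\gamma$ is strictly decreasing on $[0,\infty[$. Hence
\[
\int\chi_0(x)\zeta_3(y)\,d\PP\ge c_0m_1m_2
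\]
for a constant $c_0\in\,]0,1]$. Let $P=\PP\{y\in[y',y'+7]\}$. Lemma \ref{second} applied to $\chi=\chi_0+\epsilon\zeta_3$, with $0\le\epsilon\le1$, gives
\[
3P+2\epsilon^2-2\epsilon c_0m_1m_2\ge-CL^{-1/2}.
\]
Choose $\epsilon=c_0m_1m_2/2$. Since $P\le C\int g(x)e^{-|x-x'|}dx$, we obtain \eqref{step1}.

{\sc Step 2.} If $x'\le-\delta L$, the integral in \eqref{step1} is at most $1/N+e^{-\delta L}$ by \eqref{norm}. So $\Psi(x')\ge c\log L$.

{\sc Step 3.} We have $\nu(]-\infty,0[)\ge1/N$. By Lemma \ref{first} and \eqref{Krange} there is $x'\le1$ with $\Psi(x')\le C$. For this $x'$ the integral in \eqref{step1} is at least $c$. The half-line $x<0$ contributes at most $1/N$ to it, so
\begin{equation}\label{mass0}
\int_0^Cg\ge c .
\end{equation}
Suppose $g$ has mass at least $c$ within distance $C$ of $kL$. By \eqref{cross}, $\Psi(x)\le C$ at some point $x$ of that interval. Then $\mu(x+L)\ge c$ by \eqref{jen}. Using this twice proves the first assertion.

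{\sc Step 4.} Apply Lemma \ref{second} to $\cos(2\pi x/L)$ and to $\sin(2\pi x/L)$, and add. Since $\int G(h)\cos(2\pi h/L)\,dh\ge1-CL^{-2}$, we get
\[
\iint g(x)g(x')\Big(1-\cos\frac{2\pi(x-x')}L\Big)dx\,dx'=1-\Big|\int g(x)e^{2\pi ix/L}dx\Big|^2\le CL^{-1/2}.
\]
With \eqref{mass0}, this gives $\mu(x+L)\le CL^{-1/2}$ for $x\in[\delta L,2\delta L]$. By \eqref{jen}, $\Psi\ge c\log L$ on this interval.
\end{proof}

\subsection{Lower bounds for the profile}
We now compare $g$ with a profile obtained by adding a very small mass at one level. Put
\[
\hat U=\min\{U_+,N^2\},\qquad\hat\gamma(\tau)=\exp(-\tau-e^{-\tau}/4),\qquad\hat\Psi(x)=1+\int\hat\gamma(\tau)\,\hat U(x+L+\tau)\,d\tau .
\]

\begin{lemma}[Adding mass]\label{add}
Let $x_0\in\R$ and $U_0=\min\{U(x_0),N\}$. Then
\begin{align}
U_0&\le CK\,\hat\Psi(x_0),\label{addA}\\
e^{U_0}\inf_{y\in[x_0-1,x_0]}\int_{-\infty}^{x_0-1}g(x)G(y-x)\,dx&\le C\,\hat\Psi(x_0).\label{addB}
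\end{align}
\end{lemma}

\begin{proof}
Let $\xi=x_0-1/q$, $\epsilon=e^{-2N}$ and $\bar g=g+\epsilon e_\xi$. Bars denote quantities computed from $\bar g$. Thus $\bar V=V+v\one_{x>\xi}$ with $v=\epsilon e^{q\xi}$. By \eqref{min} and \eqref{cross},
\begin{equation}\label{gain}
E(\bar g)-E(g)\ge\epsilon(1-C\theta).
\end{equation}

{\sc Step 1: the change of energy.} If $y\le\xi$, then $\bar W=W$.

If $x\le\xi<y$, then $\bar t\le t$. Since $W\ge\frac12g(x)G(h)$,
\[
\bar W-W\le W\Big[\Big(\frac{g(y)}{\bar g(y)}\Big)^\theta-1\Big]\le-\frac{\theta\epsilon}2\,g(x)G(h)\,\frac{e_\xi(y)}{\bar g(y)} .
\]

Now let $\xi<x<y$ with $g(x)>0$. Then $\bar t\ge t$ and $1-\bar t^N=(1-t^N)V(y)/\bar V(y)$. By Lemma \ref{ker}(1),
\[
\bar\Phi-\Phi\le\int_{t^N}^{\bar t^N}\ell(r^{1/N})\frac{dr}r\le\frac{\beta(\bar t)}{t^N}\log\frac{\bar V(y)}{V(y)}\le\beta(\bar t)\frac v{V(x)}=\beta(\bar t)\frac{\epsilon e_\xi(x)}{g(x)} .
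\]
Using $e^{\theta\bar\Phi}-e^{\theta\Phi}\le\theta e^{\theta\bar\Phi}(\bar\Phi-\Phi)$, we obtain
\[
\bar W-W\le\epsilon\,e_\xi(x)G(h)\,e^{\theta(\bar\Phi+\beta(\bar t))}.
\]
This bound is clear also when $g(x)=0$. Inserting these estimates in \eqref{gain} yields
\begin{equation}\label{balance}
\frac12\int\frac{e_\xi(y)}{\bar g(y)}\int_{-\infty}^\xi g(x)G(y-x)\,dx\,dy\le C+\iint e_\xi(x)G(h)\,\frac{e^{\theta(\bar\Phi+\beta(\bar t))}-1}\theta\,dx\,dy .
\end{equation}

By \eqref{slope},
\begin{equation}\label{nearx0}
\bar g\le e\,g(x_0)+qe^{-2N}\le3e^{-U_0}\quad\text{on }]\xi,x_0],\qquad\text{and}\qquad\int_\xi^{x_0}e_\xi\ge\frac12 .
\end{equation}
So the left side of \eqref{balance} is at least $c$ times the left side of \eqref{addB}. Both claims will follow once we bound the right side of \eqref{balance} by $C\hat\Psi(x_0)-c(U_0)_+/K$.

{\sc Step 2: the right side of \eqref{balance}.} By Lemma \ref{ker}(2),
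\begin{equation}\label{conv}
\int e_\xi(x)G(y-x)\,dx\le C\hat\gamma(y-x_0-L).
\end{equation}
Also $\bar U(y)\le2N+q(y-\xi)$ for $y>\xi$. Where $y>\xi+N$ we therefore have $\bar\Phi+\beta(\bar t)\le N(y-\xi)$. By \eqref{conv} and $\theta\le N^{-2}$, this region contributes at most $1$.

Where $y\le\xi+N$ we have $\bar U(y)\le\hat U(y)$. Hence $\bar\Phi+\beta(\bar t)\le A_1-A_2$, with
\[
A_1=\hat U(y)+Q(h,\bar w)_++\beta(\bar t),\qquad A_2=Q(h,\bar w)_- .
\]
Both numbers lie in $[0,CN^2]$, so $(e^{\theta(A_1-A_2)}-1)/\theta\le CA_1-cA_2$.

Consider $A_1$. The region $h<L/2$ contributes at most $1$, by Lemma \ref{ker}(2). Let $h\ge L/2$, and note that $\bar w\le\hat U(y)+2L$ because $\bar g\le2q$.
\begin{itemize}
\item If $\hat U(y)\le L$, then $\bar t^2\le CK^{-1/2}$ and $Q(h,\bar w)_+\le\ell(\bar t)\bar w_+$. So $A_1\le\hat U(y)+1$.
\item If $\hat U(y)>L$, then $\bar w\le3\hat U(y)$. Either $\bar t\le1/2$ and $\beta(\bar t)\le1$, or $\bar w\ge qh-N\ge N\ge\beta(\bar t)$. With \eqref{Q2}, this gives $A_1\le C\hat U(y)$.
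\end{itemize}
By \eqref{conv}, the total contribution of $A_1$ is at most $C\hat\Psi(x_0)$.

For $A_2$, keep only the set where $x\in\,]\xi,x_0]$ and $h\in[L,L+1]$. It has measure at least $c$ for $e_\xi(x)G(h)\,dx\,dy$. On it, \eqref{Q3} and \eqref{nearx0} give $A_2\ge\frac cK\big((U_0)_+-2-\hat U(y)\big)$. This proves the required bound.
\end{proof}

\begin{lemma}[Lower bounds]\label{lower}
For $0\le j\le n-2$ and $0\le\tau\le L$ we have $U(-jL+\tau)\le q/4$. If $p=p_-$, then also $g(-(n-1)L)>0$.
\end{lemma}

\begin{proof}
Let $\delta'=\delta/(n+4)$. For $1-n\le k\le4$ put
\[
T_k=[-(k+n)\delta'L,\ 3(k+n)L],\qquad M_k=1+\sup_{\tau\in T_k}\frac{\hat U(kL+\tau)}{\omega(\tau)} .
\]
On each $T_k$ we have $\omega\le2N^\delta$. Moreover $T_k+[-\delta'L,3L]=T_{k+1}$ and $\omega(\tau+\tau')\le3\omega(\tau)\omega(\tau')$. The integral of $N^2\hat\gamma$ outside $[-\delta'L,3L]$ is at most $1$. Hence
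\begin{equation}\label{rec}
\hat\Psi(kL+\tau)\le CM_{k+1}\,\omega(\tau)\qquad\text{for }\tau\in T_k,\ k\le3 .
\end{equation}

Let $k\in\{1,2,3\}$, $\tau\in T_k$ and $x_0=kL+\tau$. By Lemma \ref{loc}, $g$ has mass at least $c$ within distance $C$ of $(k-1)L$. So the infimum in \eqref{addB} is at least $e^{-C\omega(\tau)}$, and
\[
\min\{U(x_0),N\}\le(C+\log M_{k+1})\,\omega(\tau).
\]
The right side is less than $N$, because $M_{k+1}\le1+N^2$. Thus $M_k\le C+\log M_{k+1}$. Applying this three times gives
\[
M_3\le CL,\qquad M_2\le C\log L,\qquad M_1\le C\log\log L .
\]

For $0\le j\le n-1$ and $\tau\in T_{-j}$, \eqref{addA} and \eqref{rec} give
\begin{equation}\label{rec2}
\min\{U(-jL+\tau),N\}\le CKM_{1-j}\,\omega(\tau).
\end{equation}
By induction, $M_{-j}\le CK^{j+1}\log\log L$ for $j\le n-2$. Indeed, at each of these steps \eqref{Krange} shows that the right side of \eqref{rec2} is at most $N^{1-8\delta}<q/4$, so the minimum on the left equals $U$. This proves the first claim.

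Finally, take $j=n-1$ and $\tau=0$ in \eqref{rec2}. The right side is at most $CK^n\log\log L$, which is less than $N$ when $p=p_-$. So $U(-(n-1)L)$ is finite.
\end{proof}

\subsection{Upper bounds and the gap}
The estimates for $U$ in the last proof carry the factor $\log\log L$. We now prove estimates in the opposite direction, away from the steps, with the larger factor $\log L$. The difference between these factors produces the discontinuity.

For $0\le j\le n-1$ let
\[
Z_j=-jL+\Big(\,]-\infty,-\delta L-2j]\ \cup\ [\delta L+2j,\ 2\delta L-2j]\Big).
\]

\begin{lemma}[Upper bounds]\label{upper}
For $0\le j\le n-1$ we have $\Psi\ge cK^j\log L$ on $Z_j$. If $j\ge1$, then also
\[
\mu(x+L)\le\exp(-cK^j\log L)\qquad\text{for }x\in Z_j .
\]
\end{lemma}

\begin{proof}
The case $j=0$ is Lemma \ref{loc}. By \eqref{jen}, the bound for $\mu$ implies the bound for $\Psi$. So we assume the bound for $\Psi$ for some $j\le n-2$ and prove the bound for $\mu$ for $j+1$.

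Let $A=K^{j+1}\log L$. By \eqref{Krange}, $N^{1/(2n)}\le A\le N^{1-9\delta}$. Put
\[
\xi_0=-jL-\delta L-2j-1,\qquad\xi_1=-jL+\delta L+2j,\qquad\xi_2=-jL+2\delta L-2j-1,
\]
and let $J_0=\,]-\infty,\xi_0[$ and $J=[\xi_1,\xi_2[$. Both $J_0+[0,1]$ and $J+[0,1]$ lie in $Z_j$. Lemma \ref{first} gives
\begin{equation}\label{tail}
\nu(J_0)\le e^{-cA},\qquad\iint_{x<\xi_0}W\le2e^{-cA}.
\end{equation}
These bounds are trivial if $\nu(J_0)=0$.

Next we show that $F_J\le e^{-cA}$. The integrand of $F_J$ is at most $CNW$, so \eqref{tail} handles the region $x<\xi_0$.

In the region $\xi_0\le x<y\le\xi_2+1$ we have $h\le3\delta L+1$, and $W\le CqG(h)$ by \eqref{slope}. By Lemma \ref{ker}(2), this region contributes at most $CN^2L\exp(-cp^{1-3\delta})$.

There remains the region $y>\xi_2+1$. Since $\tilde\chi$ is non-increasing on $[\xi_2,\infty[$, only points $x<\xi_2$ contribute. For them, both $a'$ and $t^N$ are at most
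\[
\frac{V(\xi_2)}{V(\xi_2+1)}\le q\,e^{U(\xi_2+1)-q}\le e^{-q/2},
\]
by Lemma \ref{lower}. Hence $\ell(t)\le C$, and the contribution is at most $Ce^{-q/2}$. This proves $F_J\le e^{-cA}$.

Either $\nu(J)\le F_J$, or Lemma \ref{first} gives $cK^j\log L\le C+\frac CK\log(1/\nu(J))$. In both cases $\nu(J)\le e^{-cA}$. Finally,
\[
\mu(y)\le\nu([y-1,y+1[)+e^{-q},
\]
and $[y-1,y+1[\ \subset J_0\cup J$ whenever $y\in Z_{j+1}+L$. The induction is complete.
\end{proof}

\begin{proposition}[Gap]\label{gap}
There is $\eta=\eta(N,n,\delta)>0$ such that, for every $p\in I$ and every optimizer $u\in\C_p$ for $S_0(p)$,
\[
\text{either}\quad\varphi(p,u)=0\qquad\text{or}\quad\varphi(p,u)\ge\eta .
\]
The first alternative holds if $p=p_+$, and the second holds if $p=p_-$.
\end{proposition}

\begin{proof}
Suppose $\varphi(p,u)>0$. Then $\nu(]-\infty,b[)>0$, and Lemma \ref{first} provides $x\le b+1$ with
\begin{equation}\label{top}
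K\Psi(x)\le CN .
\end{equation}
On $Z_{n-1}$, Lemma \ref{upper} and $p\ge p_-$ give $K\Psi\ge cK^n\log L\ge cN\sqrt{\log\log N}$. Hence $x\notin Z_{n-1}$. Since $[b-2,b+1]\subset Z_{n-1}$, it follows that
\[
2<b-x\le\tfrac52\delta L+2n .
\]
Apply \eqref{jen} with $\tau=1-L$, for which $\omega(\tau)\le N$. With \eqref{top}, this gives
\[
\varphi(p,u)\ge\mu(x+1)\ge\exp(-CNe^{2N})=:\eta .
\]
This proves the dichotomy.

Still assuming $\varphi(p,u)>0$, apply \eqref{jen} with $\tau=b-x$, and bound $\mu(b+L)$ by Lemma \ref{upper}. We get
\[
K\Psi(x)\ge cN^{-5\delta}K^n\log L .
\]
At $p=p_+$ the right side equals $cN\log L$, contradicting \eqref{top}. So $\varphi(p_+,u)=0$.

If $p=p_-$, then $g>0$ on $[-(n-1)L,b]$ by Lemma \ref{lower} and \eqref{slope}. So $\varphi(p_-,u)>0$.
\end{proof}

\section{Non-uniqueness}\label{sfinal}

We now fix $N$ and $s$ for which Proposition \ref{gap} holds.

\subsection{Sobolev and Hardy--Sobolev optimizers}
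The next lemma applies to almost optimizers, so that it covers all three theorems.

\begin{lemma}[Coexistence]\label{coex}
There is $\eps_0>0$ with the following property. Suppose that nonempty sets $\M_p\subset\C_p$, $p\in I$, satisfy:
\begin{itemize}
\item[(i)] $R_0(p,u)\le S_0(p)+\eps_0$ for all $p\in I$ and $u\in\M_p$;
\item[(ii)] if $p_k\to p$ and $u_k\in\M_{p_k}$, then up to a subsequence, dilations and multiples, $(p_k,u_k)\to(p,u)$ for some $u\in\M_p$.
\end{itemize}
Then for some $p\in I$ the set $\M_p$ contains two functions which are not equivalent.
\end{lemma}

\begin{proof}
If $\eps_0$ is small enough, the inequality in (i) implies
\[
\varphi(p,u)\ne\eta/2,\qquad\varphi(p,u)>\eta/2\ \text{ if }p=p_-,\qquad\varphi(p,u)<\eta/2\ \text{ if }p=p_+ .
\]
Otherwise Lemma \ref{comp} and \eqref{cont} would produce an optimizer violating Proposition \ref{gap}. Consider the sets
\[
\{p\in I:\varphi(p,u)\ge\eta/2\text{ for some }u\in\M_p\},\qquad\{p\in I:\varphi(p,u)\le\eta/2\text{ for some }u\in\M_p\}.
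\]
They are nonempty and cover $I$. They are closed by (ii) and \eqref{cont}. As $I$ is connected, they have a common point $p$. There we find $u,v\in\M_p$ with $\varphi(p,u)<\eta/2<\varphi(p,v)$, and these functions are not equivalent.
\end{proof}

\noindent$\bullet$ {\em Proof of Theorem \ref{main}}: Let $\M_p$ be the set of optimizers for $S_0(p)$ in $\C_p$. It is nonempty by \cite[Proposition 3.1]{BMS}. Condition (i) is trivial and (ii) is Lemma \ref{comp}. \qed

\medskip
\noindent$\bullet$ {\em Proof of Theorem \ref{mainH}}: Let $\M_p$ be the set of optimizers for $S_\alpha(p)$ in $\C_p$. It is nonempty by \cite[Theorem 1.1]{MM}, and (ii) is again Lemma \ref{comp}.

To prove (i), let $\alpha_k\to0$ and $p_k\to p$, and let $u_k$ be optimizers for $S_{\alpha_k}(p_k)$ with $[u_k]_{s,p_k}=1$. By \eqref{HH} and upper semicontinuity,
\[
\limsup_kR_0(p_k,u_k)\le\limsup_kS_{\alpha_k}(p_k)\le S_0(p)=\lim_kS_0(p_k).
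\]
Since $I$ is compact, (i) holds for all sufficiently small $\alpha$. \qed

\subsection{Ground states}

\noindent$\bullet$ {\em Proof of Theorem \ref{mainG}}: Let $r=q-\rho>p$, and define $\vartheta\in\,]0,1[$ by $1/r=\vartheta/q+(1-\vartheta)/p$. To \eqref{P1}, \eqref{P2} and \eqref{P3} we associate the quotients
\[
\frac{[u]_{s,p}^p-\rho\|u\|_p^p}{\|u\|_q^p},\qquad\frac{[u]_{s,p}^p}{\|u\|_r^p},\qquad\Big(\frac{[u]_{s,p}^\vartheta\|u\|_p^{1-\vartheta}}{\|u\|_r}\Big)^{p/\vartheta},
\]
on the respective spaces. In each case let $\Sigma_\rho(p)$ be the infimum and $\M_p$ the set of minimizers in $\C_p$. By symmetric decreasing rearrangement \cite{AL,FS}, the infimum may be taken in $\C_p$. It is positive for small $\rho$.

In the first two cases, a suitable multiple of a minimizer is a ground state. In the third case the same is true after a dilation. Indeed, minimizing $([u]_{s,p}^p+\|u\|_p^p)/\|u\|_r^p$ over the dilations of $u$ gives a constant times the $\vartheta$-th power of the third quotient. So it suffices to check the hypotheses of Lemma \ref{coex}.

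Smooth compactly supported functions are dense in these spaces. Hence $\Sigma_\rho(p)$ is upper semicontinuous in $(\rho,p)$ up to $\rho=0$, where it equals $S_0(p)$ by scale invariance. For $u\in\M_p$, H\"older's inequality bounds $R_0(p,u)$ in the three cases by
\[
\Sigma_\rho(p)+\rho|B|^\theta,\qquad|B|^{p/r-p/q}\,\Sigma_\rho(p),\qquad\Sigma_\rho(p).
\]
As in the previous proof, (i) follows for all small $\rho$.

Fix such a $\rho$. Let $p_k\to p$, and let $u_k\in\C_{p_k}$ have quotient $\Sigma_\rho(p_k)+o(1)$. We show that a subsequence converges as in (ii). Taking $p_k=p$ then also shows that $\M_p$ is nonempty.

{\sc Case 1}: problem \eqref{P1}. Since $N>sp^2$, we have $\Sigma_\rho(p)<S_0(p)$ by \cite[Section 3.1]{MPSY}. Normalize $\|u_k\|_{q_k}=1$ and apply Lemma \ref{split} with $\alpha=0$. By \eqref{radial} and dominated convergence, $\|u_k\|_{p_k}\to\|u\|_p$. Thus
\[
\Sigma_\rho(p)\ge[u]_{s,p}^p-\rho\|u\|_p^p+S_0(p)d^{p/q}\ge\Sigma_\rho(p)(1-d)^{p/q}+S_0(p)d^{p/q}.
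\]
This forces $d=0$ and equality throughout. So $u\in\M_p$ and the seminorms converge.

{\sc Case 2}: problems \eqref{P2} and \eqref{P3}. Normalize $[u_k]_{s,p_k}=1$. For \eqref{P3}, use a dilation to arrange also $\|u_k\|_{p_k}=1$, so that $u_k\le C|z|^{-N/p_k}$. Along a subsequence $u_k\to u$ a.e. By \eqref{radial} and dominated convergence, $\|u_k\|_{q_k-\rho}\to\|u\|_r$. This limit is positive because the quotients are bounded.

Fatou's lemma gives $[u]_{s,p}\le1$, and also $\|u\|_p\le1$ for \eqref{P3}. By upper semicontinuity of $\Sigma_\rho$, a strict inequality would make the quotient of $u$ smaller than $\Sigma_\rho(p)$. Hence $[u]_{s,p}=1$ and $u\in\M_p$. \qed

\end{document}
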